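\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\C{\mathbf C}\def\Z{\mathbf Z}\def\Q{\mathbf Q}\def\P{\mathbf P}\def\A{\mathbf A}
\def\a{\alpha}\def\b{\beta}\def\g{\gamma}\def\d{\delta}
\def\rk{\operatorname{rk}}\def\ord{\operatorname{ord}}
\def\IC{\mathrm{IC}}\def\SS{\mathrm{SS}}
\def\sp#1{\langle #1\rangle}
\def\pf{\noindent\textit{Proof.} }
\def\fin{\hfill$\Box$\par\medskip}

\title{SUBVARIETIES OF ALGEBRAIC TORI WITH EULER CHARACTERISTIC ONE}
\author{Claude}
\date{Autonomous unpublished manuscript}
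\begin{document}
\maketitle

\begin{abstract}
We classify, in every dimension and codimension, the subvarieties of a complex torus whose intersection complex has Euler characteristic one. The first part attaches to such a variety a configuration of lattice vectors. In the second part we prove that the variety is a product, for the group law, of thrice-punctured lines, of quadrics attached to odd cycles, and of copies of one exceptional threefold. The list of all discriminants which occur as denominators of rational hypergeometric functions follows.
\end{abstract}

\section*{Introduction}
Let $V$ be an irreducible closed subvariety of a complex torus $T$, and let $\chi(V)$ be the Euler characteristic of the perverse sheaf $\IC_V$. For smooth $V$ this is $(-1)^{\dim V}$ times the topological Euler characteristic, and also the maximum likelihood degree. It is never negative \cite{LS1,FK}, and it vanishes exactly when $V$ has an infinite stabilizer. We determine the varieties on which it takes the value one.

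Two neighbouring problems have been solved. Kapranov \cite{Ka} and Huh \cite{Hu} showed that the varieties of maximum likelihood degree one are those with a Horn parametrization. Every family of lattice vectors with sum zero gives one of these, but its singularities usually make $\chi$ large. Loeser and Sabbah \cite{LS1} and Gabber and Loeser \cite{GL} showed that the simple objects of Euler characteristic one on $T$ are hypergeometric, but these are usually supported on all of $T$. Huh asks in \cite[Remark 12]{Hu} how the two results are related. Our varieties are the cases which belong to both theories.

The answer, Theorem \ref{main}, involves three kinds of varieties:
\begin{itemize}
\item the line $x+y=1$;
\item for odd $n$, the affine quadric $\{\Delta_n=1\}/\pm1$ ($n\ge3$) and the projective quadric $\{\Delta_n=0\}$ ($n\geq5$), where $\Delta_n$ is the quadratic form dual to $\xi_1\xi_2+\xi_2\xi_3+\dots+\xi_n\xi_1$;
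\item the threefold parametrized, up to isogeny, by $(\cos^2\theta_1,\dots,\cos^2\theta_4)$ with $\theta_1+\dots+\theta_4=0$.
\end{itemize}
We prove that $\chi(V)=1$ if and only if $V$ has finite stabilizer and is, up to translation, the closure of a product of monomial images of these varieties whose dimensions add up to $\dim V$.

For hypersurfaces the problem turns out to be the one raised by Cattani, Dickenstein and Sturmfels \cite{CDS}: which discriminants divide the denominator of a rational $A$-hypergeometric function? They conjectured that only resultants do, and proved it for toric hypersurfaces and for toric varieties of dimension at most three. Codimension two was treated in \cite{CD,CDR}. Resultants are the products of lines in our list, and the other members show exactly what must be added to the conjecture. This is explained in Section \ref{gkz}.

\medskip
\centerline{\textbf{Part I: Configurations and Horn varieties}}
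\medskip

In this part we translate the problem into one about configurations of vectors and construct the examples. We refer to \cite{GKZ,Ka,Hu} for discriminants and Horn parametrizations, and to \cite{KS} for singular supports and nearby cycles.

\section{Configurations and cuspidal forms}

Let $N$ be the lattice of one-parameter subgroups of $T$. We view its elements as linear forms on $L=\mathrm{Hom}(N,\C)$. If $C$ is a finite family of non-zero vectors of $N$, we denote by $s(C)$ its sum, by $\sp C$ its span and by $\rk C$ its rank. We write $\widehat C$ for $C$ together with $-s(C)$, this last vector being omitted if it is zero.

\begin{definition}
A \textit{configuration} is a family $B$ with $s(B)=0$. A \textit{pair} is a configuration $\{b,-b\}$, and a \textit{triple} is a configuration of three vectors and of rank two. We denote disjoint union by $+$, and write $B\sim B'$ if $B$ and $B'$ differ by pairs. For a line $\nu$ put $B_\nu=B\cap\nu$; the line is \textit{balanced} if $s(B_\nu)=0$. We write $B\approx B'$ if $s(B_\nu)=s(B'_\nu)$ for all $\nu$. For a rational subspace $S$, the image of $B\setminus S$ modulo $S$ is denoted by $B/S$.
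\end{definition}

The Horn map of $B$ is $\psi_B(u)=\prod_{b\in B}b(u)^b$, from $\P(L)$ to $T$, and $V_B$ is the closure of its image. Up to translation, $V_B$ depends only on the class of $B$ for $\approx$. The logarithm of $\psi_B$ is the gradient of $\Phi_B=\sum b\log b$, whose Hessian is
\[G_B(u)=\sum_{b\in B}\frac{b\otimes b}{b(u)}.\]
Since $G_B(u)u=0$, the graph of $\psi_B$ is dense in the conormal variety of $V_B$. We put $\rho(B)=\dim V_B$, which is the generic rank of $G_B$. The \textit{corank} of $B$ is $\rk B-\rho(B)\ge1$, and $B$ is \textit{non-defective} if its corank is one.

We assume from now on that $B$ spans $N\otimes\C$, of dimension $m$. The adjugate of $G_B(u)$ has the form $g_B(u)\,u\otimes u$. Put
\[H_B=g_B\prod_{b\in B}b,\qquad R_B=\Bigl\{y\in\C^B\Bigm|\sum y_bb=0\Bigr\},\qquad Q_u(y)=\sum b(u)y_b^2 .\]
By Jacobi's identity on complementary minors, $H_B(u)$ is, up to a constant, the determinant of $Q_u$ on $R_B/\C(1,\dots,1)$. It is the \textit{cuspidal form} of Forsg\aa rd \cite{Fo}, a polynomial of degree $|B|-m-1$ which is non-zero exactly when $B$ is non-defective.

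\begin{lemma}\label{orders}
{\rm i.} Let $m\geq2$. The order of $H_B$ along $\nu^\perp$ is at least $|B_\nu|$ if $\nu$ is balanced. Otherwise it is at least $|B_\nu|-1$, with equality if and only if $B/\nu$ is non-defective. If $B$ is non-defective, this equality holds for some unbalanced line.

{\rm ii.} Suppose that $Z=B\cap S$ spans $S$, that $s(Z)\ne0$, and that $B/S$ and $\widehat Z$ are non-defective. Then so is $B$, and a linear form in $S$ has no larger multiplicity in $H_B$ than in $H_{\widehat Z}$. If $H_{\widehat Z}$ has a factor of multiplicity two along which $Q$ has corank one, then $H_B$ has such a factor of multiplicity at most two.
\end{lemma}
\pf The function $g_B$ has at most simple poles, along the unbalanced lines, with residues $g_{B/\nu}$. It has negative degree, so it has a pole if it is non-zero. This gives i. For general $u\in S^\perp$, the kernel of $Q_u$ consists of the $y$ which are constant outside $Z$, and is identified with $R_{\widehat Z}$. The restriction of $Q_v$ to it is the form attached to $\widehat Z$. So the leading term in $\epsilon$ of $H_B(u+\epsilon v)$ is $H_{B/S}(u)H_{\widehat Z}(v)$, and ii.\ follows by semicontinuity.\fin

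\begin{lemma}\label{lines}
Let $\mathcal V$ be a manifold of dimension $m-1$ and $\g\colon\mathcal V\to\P(L)$ a holomorphic map such that $\psi_B\circ\g$ extends to a holomorphic map to $T$. Let $\mathcal C\subset\mathcal V$ be a curve mapped isomorphically onto a line contained in no $b^\perp$, and suppose that $\g$ is \'etale at the general point of $\mathcal C$. Then $B$ has a partition into configurations $C_j$, the elements of each being proportional on $\g(\mathcal C)$, such that
\[\sum_j(\rk C_j-1)\le m+K_{\mathcal V}\cdot\mathcal C.\]
\end{lemma}
\pf Each $b\circ\g$ has one simple zero on $\mathcal C$, so its divisor near $\mathcal C$ is smooth and irreducible. Put in one class $C_j$ the vectors which give the same divisor $D_j$. The order of $\psi_B\circ\g$ along $D_j$ is $s(C_j)$, which is therefore zero. The Jacobian of $\g$ vanishes along $D_j$ to order at least $\rk C_j-1$, and its degree on $\mathcal C$ is $m+K_{\mathcal V}\cdot\mathcal C$.\fin

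The general fibre of $\psi_B$ is open in a conormal space $\Lambda$ of $V_B$, whose dimension is the corank of $B$. The \textit{parts} of $B$ are the classes of vectors which are proportional on $\Lambda$. The spans of two distinct parts meet in $0$. The first statement below is a form of the structure theorems of Curran--Cattani \cite{CC} and Furukawa--Ito \cite{FI}.

\begin{proposition}\label{parts}
{\rm i.} The parts $C_j$ of $B$ are non-defective configurations, and $\rho(B)=\sum\rho(C_j)$.

{\rm ii.} The union of the parts whose restrictions lie in a given two-dimensional subspace of $\Lambda^*$ has corank at most two.

{\rm iii.} If $B$ has corank two, then each $B/\sp{C_j}$ is non-defective.
\end{proposition}
\pf Apply Lemma \ref{lines} to the projectivized conormal bundle of the smooth locus of $V_B$ and to a line in a fibre. We get $\sum(\rk C_j-1)\le\rho(B)\le\sum\rho(C_j)$. This proves i., and shows that the Jacobian divisor is $\sum\rho(C_j)D_j$.

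Let $C$ be the union in ii. We may assume that it has at least two parts and that $\dim\Lambda\geq3$. Blow up the intersection of the corresponding $D_j$. The Jacobian has order $1+\rho(C)$ along the exceptional divisor, and this order is at least $\rk C-1$.

In iii., let $T_j$ be the subtorus with Lie algebra $\sp{C_j}$. Each $\Lambda$ contains a line of $C_j^\perp$, so $V_B$ projects into $V_{B/\sp{C_j}}\subset T/T_j$. The tangent space of $V_B$ does not contain $\sp{C_j}$, so the projection has dimension at least $m-2-(\rk C_j-1)$.\fin

\begin{remark}\label{regular}
Let $B$ be non-defective. We call a line $\nu$ \textit{regular} if the bound of Lemma \ref{orders} i.\ is attained; this depends only on the class of $B$ for $\approx$. If $\nu$ is regular and balanced, $\psi_B$ is an immersion at the general point of $\nu^\perp$. Hence either $B/\nu$ is non-defective, or it has corank two and one of its parts has non-zero sum in $B$.
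\end{remark}

\section{Tight sums}

\begin{definition}
A sum of configurations is \textit{tight} if $\rho$ is additive on it. A configuration $B$ is \textit{decomposable} if $B\approx B_0+B_1$, where the sum is tight and $\rho(B_0),\rho(B_1)\ge1$.
\end{definition}

The Horn variety of a tight sum is the closure of the product of those of its terms. A sum of two configurations whose spans meet in at most a line is tight. By Proposition \ref{parts}, every tight sum can be refined into one with non-defective terms.

\begin{notation}\label{U}
Let $C_0,\dots,C_k$ be non-defective, with spans $S_j$ generating $N\otimes\C$. We denote by $U$ the cokernel of $L\to\bigoplus S_j^*$, by $W_j$ the image of $S_j^*$ in $U$, and by $w_j(u)\in W_j$ the image of $u|_{S_j}$. Thus $\sum w_j=0$, and $U^*$ is the space of relations between the $S_j$. We put $W_I=\sum_{j\in I}W_j$ and $S_I=\sum_{j\in I}S_j$.
\end{notation}

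\begin{lemma}\label{hall}
The sum $\sum C_j$ is tight if and only if $\dim S_I>\sum_{j\in I}\rho(C_j)$ for every non-empty $I$.
\end{lemma}
\pf The condition is necessary because partial sums of a tight sum are tight. The image of $G_{C_j}(u)$ is $S_j\cap u^\perp$, and these spaces are independent exactly when the $w_j(u)$ span $U$. The condition says that $\dim W_I\geq\dim U-k+|I|$ for proper $I$. By Rado's theorem \cite{Ra}, general vectors $v_j\in W_j$ then span $U$ even if one of them is omitted. So they satisfy a relation with non-zero coefficients, and this provides a suitable $u$.\fin

\begin{lemma}\label{constant}
Let $W_j$ be subspaces of a vector space such that general $v_j\in W_j$ are independent. Suppose that a fixed vector $\d$ lies in their span, and let $I$ be the support of its expansion. Then $\dim W_I=|I|$.
\end{lemma}
\pf Differentiating the expansion with respect to $v_j$, for $j\in I$, shows that $W_j\subset\sp{v_i:i\in I}$.\fin

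\begin{lemma}\label{jacobian}
Let $B$ be non-defective and decomposable. Write $B\approx C_0+\dots+C_k$ as a tight sum of non-defective terms with $\rho(C_j)\ge1$, where $k\ge1$ is minimal. Then $g_B=J^2\prod g_{C_j}$ with $J=\det(w_1,\dots,w_k)$. The polynomial $J$ is irreducible of degree $k$. Its zero set contains $S_j^\perp$, and is smooth at the general point of this space.
\end{lemma}
\pf We have $\dim U=k$, and the exterior product of the hyperplanes $S_j\cap u^\perp$ is $J(u)u$, whence the formula. The case $k=1$ is clear. For $k\ge2$, minimality gives $\dim W_I>|I|$ for $0<|I|<k$.

Let $\Delta_j$ be the determinant of the vectors $v_i\in W_i$, $i\ne j$. It is irreducible. Indeed, suppose that $v_i$ and $v_l$ occur in different factors. The mixed derivative of $\log\Delta_j$ then vanishes, which means that $v_i^*(W_l)=0$ or $v_l^*(W_i)=0$ for the dual basis. This contradicts Lemma \ref{constant}.

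Now substitute $w_j=(-1)^j\Delta_jv_j$. Then $J$ becomes $\pm\Delta_0\cdots\Delta_k$. A factor of $J$ becomes a polynomial having the same degree in every $v_j$, and no proper non-empty subproduct has this property. So $J$ is irreducible. The last assertion follows since $\Delta_j$ is a simple factor and $w_j$ vanishes on it.\fin

\begin{lemma}\label{separation}
Suppose that $H_B$ is a non-zero square and that $B=D_0\sqcup D_1$. If $\sp{D_0}\cap\sp{D_1}$ lies in a rational plane $\Pi$ which contains neither $D_0$ nor $D_1$, then $B$ is decomposable.
\end{lemma}
\pf Put $S_i=\sp{D_i}+\Pi$. Let $g_i$ be $g_{\widehat D_i}$, computed in $S_i$, and let $P_i$ be the determinant of $G_{\widehat D_i}$ on $\Pi^\perp\subset S_i^*$. Then $g_B=P_0g_1+P_1g_0$. If $P_0$ were zero we would have $g_0\ne0$, and the curves cut on $V_{\widehat D_0}$ by the cosets of the subtorus of $\Pi$ would have constant logarithmic Gauss map. This variety would be invariant under a subtorus, which is impossible for a Horn variety. So $g_B=P_0P_1(f_0+f_1)$ with $f_i=g_i/P_i$.

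If neither $f_i$ comes from $\Pi^*$, then $f_0+f_1$ has a simple zero whose projections to $S_0^*$ and $S_1^*$ are general, and $H_B$ is not a square. So assume that $f_0$ comes from $\Pi^*$. There is then a local function $\Psi$ on $\Pi^*$, homogeneous of degree one, such that the Hessian of $\Phi_{\widehat D_0}-\Psi$ has a two-dimensional kernel. The fibres of the gradient of this function are linear, by biduality.

On such a fibre, $\log\psi_{\widehat D_0}$ is constant modulo $\Pi$. So every class $K\subset\widehat D_0$ of vectors proportional on the fibre has $s(K)\in\Pi$. Put $B_0=\sum_K\widehat K$, and let $B_1$ consist of $\widehat D_1$ and the non-zero $s(K)$. Then $B\sim B_0+B_1$. Since $\psi_{B_0}$ is constant on the fibres, $\rho(B_0)\le\dim S_0-2$. Also $\rho(B_1)\le\dim S_1-1$. These two positive bounds add up to $m-1$.\fin

\section{Admissible configurations}

We use the same notation for a perverse sheaf and its regular holonomic $\mathcal D$-module, and write $\SS$ for the singular support. We need four known results.

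(a) The Euler characteristic of a perverse sheaf on $T$ is the degree of its characteristic cycle over $L$ \cite{FK}.

(b) The Mellin transform $\mathcal M\mapsto\C(L)\otimes_{\C[L]}\mathcal M$ is exact on holonomic modules and turns convolution into tensor product. Its dimension is the Euler characteristic \cite{LS1,LS2}. A difference module of dimension one is that of a function $c^u\prod\Gamma(b+a)^{n_{b,a}}$. Here $b$ runs over primitive vectors up to sign and $a$ over $\C/\Z$, and the integers $n_{b,a}$ are unique (Ore--Sato; see \cite{LS2}).

(c) The Fourier transform of monodromic regular holonomic modules preserves simplicity and characteristic cycles \cite{Br}.

(d) The singular support of nearby cycles lies in the limit of the singular supports of the fibres \cite{Gi}. In particular, if $W_0$ is a component of the limit of a family of varieties $W_t$, then $\SS(\IC_{W_0})\subset\lim\SS(\IC_{W_t})$, because $\IC_{W_0}$ is a constituent of the nearby cycles.

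If the conormal variety of $V$ does not dominate $L$, its fibres over $L$ have constant tangent direction, because it is Lagrangian. They are then cosets of one subtorus. So by (a), $\chi(V)\ne0$ if and only if the conormal variety dominates $L$, if and only if $V$ has finite stabilizer.

Suppose that $B$ generates $N$. Let $\pi\colon(\C^*)^B\to T$ be the map $c\mapsto\prod c_b^{\,b}$, let $X_B$ be the closure of its kernel, and let $\nabla_B$ be the closure of $\pi^{-1}(V_B)$ in $\C^B$. These two cones are projectively dual. For $a\in\C^B$, the operators $\partial^{v_+}-\partial^{v_-}$ of the ideal of $X_B$ induce Horn's operators on the functions $c^a\pi^*f$. We denote by $\Gamma_{B,a}$ the difference module which they define, and put $\Gamma_B=\Gamma_{B,0}$. Up to sign conventions, it is the module of $\prod\Gamma(b+a_b)$.

\begin{lemma}\label{fourier}
Let $\mathcal M$ be a simple holonomic module on $T$ with non-zero Mellin transform, and let $\mathcal N$ be the minimal extension of $c^a\pi^*\mathcal M$ to $\C^B$. The Mellin transform of $\mathcal M$ is $\Gamma_{B,a}$ if and only if the Fourier transform of $\mathcal N$ is supported on $X_B$.
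\end{lemma}
\pf Each weight space of $\mathcal N$ is torsion free over $\C[L]$, and its localization is the Mellin transform. The $\partial_b$ become invertible after localization. If the support lies in $X_B$, some weight vector is killed by the ideal of $X_B$, and it generates $\Gamma_{B,a}$. Conversely, let $\g$ be a generator with $\partial^v\g=\g$. The operators $\partial^v$ act on $\C[L]\g$ by translations, so the $\partial^v-1$ are locally nilpotent there. This space meets $\mathcal N$ non-trivially, and $\mathcal N$ is simple.\fin

\begin{definition}
A configuration $B$ is \textit{admissible} if the Mellin transform of $\IC_{V_B}$ is $\Gamma_B$. When $B$ generates $N$, this means that all the covectors in $\SS(\IC_{\nabla_B})$ belong to $X_B$.
\end{definition}

\begin{proposition}\label{dictionary}
We have $\chi(V)=1$ if and only if $V$ is a translate of $V_B$ for an admissible $B$. This $B$ is unique up to $\sim$.
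\end{proposition}
\pf Let $\chi(V)=1$. By (b), after a translation the Mellin transform is that of $\prod_{b\in B}\Gamma(b+a_b)$, for a family $B$ of primitive vectors. For each character $k$, a generator of $\IC_V$ is then killed by an operator $qx^k-p$, where $p,q\in\C[L]$ and $p/q$ has leading term $\prod b^{\,b(k)}$. The symbols of these operators vanish on the conormal variety of $V$, which dominates $L$. Hence $s(B)=0$ and $V=V_B$.

We may assume that $B$ generates $N$. An automorphism of the field of coefficients $\C$ fixes $\IC_V$ and preserves singular supports. By Lemma \ref{fourier} and (c), the Mellin transform is unchanged if the numbers $e^{2\pi ia_b}$ are conjugated. So on each line their divisor is that of a product of powers of polynomials $z^n-1$. Gauss's multiplication formula then gives a configuration with $a=0$. The rest follows from (b).\fin

An isogeny maps a Horn variety finitely and birationally onto its image. By uniqueness, admissibility therefore does not depend on the lattice containing $B$. A curve with $\chi=1$ is normalized by a thrice-punctured line, whose Mellin transform is Euler's beta function. So an admissible non-defective configuration is $\sim\emptyset$ in rank one, and is $\sim$ a triple in rank two.

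\begin{lemma}\label{factors}
A tight sum of admissible configurations is admissible. If $B=C+B'$ is tight, $C$ is non-defective and $\chi(V_B)=1$, then $\chi(V_C)=1$.
\end{lemma}
\pf In a tight sum, $\IC_{V_B}$ is a constituent of the convolution of the intersection complexes of the factors. As $\chi(V_B)\neq0$, the first claim follows from (b).

For the second, let $T_C$ be the subtorus of $\sp C$. The map $V_{B'}\to T/T_C$ is generically finite onto its image. So over a small general open subset of this image, $V_B$ is a union of products of $V_C$ by manifolds. If the conormal variety of some $Y\subsetneq V_C$ lies in $\SS(\IC_{V_C})$ and dominates $\sp C^*$, then that of $Y\cdot V_{B'}$ lies in $\SS(\IC_{V_B})$ and dominates $L$. This contradicts (a).\fin

We call $\{\a,-2\a,\g,-2\g,\a+\g\}$, with $\a$ and $\g$ independent, a \textit{Veronese configuration}.

\begin{proposition}\label{minors}
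Let $B$ be admissible and non-defective. Then $H_B$ is a square. Suppose that $Z=B\cap S$ spans $S$, and that $B/S$ and $\widehat Z$ are non-defective.

{\rm i.} If $s(Z)\ne0$, then $\widehat Z$ is admissible.

{\rm ii.} If $s(Z)=0$ and $\dim S\le2$, then up to pairs $Z$ is empty, a triple or a Veronese configuration.

{\rm iii.} If $Z=\{b\}$, then $B/b$ is admissible, and $H_{B/b}$ is the restriction of $H_B$ to $b^\perp$.
\end{proposition}
\pf The Fourier transform of $\IC_{\nabla_B}$ is simple and equivariant, so it is $\IC_{X_B}$. By Picard--Lefschetz theory \cite{Br}, the vanishing cycles along $\nabla_B$ of the transform of $\IC_{X_B}$ form the orientation system of the vanishing sphere of a nodal hyperplane section. The Hessian of the node is $Q_u$, so this is the local system of $\sqrt{H_B}$. It is trivial for $\IC_{\nabla_B}$, so $H_B$ is a square.

i. Take a general $u\in S^\perp$ and the point $c=(b(u))_b$ of $\nabla_B$. The arcs $u+\epsilon v$ and their torus translates show that one component of the tangent cone at $c$ is the cylinder over $\nabla_{\widehat Z}$, in the coordinates $(c_b)_{b\in Z}$ and $\sum_{b\notin Z}c_b$. By (d), the Fourier transform of $\IC_{\nabla_{\widehat Z}}$ is supported on the set of $\xi\in X_B$ which are constant outside $Z$. This set has $X_{\widehat Z}$ as a component. The support is irreducible and contains $X_{\widehat Z}$, so it equals $X_{\widehat Z}$.

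ii. A power $D$ of the equation of $V_B$ gives a recurrence with constant coefficients for $R\prod\Gamma(b)$, where $R\neq0$ is a polynomial. Translate the variable by $\lambda u$, with $u\in S^\perp$ general, and let $\lambda\to\infty$. Since $s(B\setminus Z)=0$, the ratios of the Gamma factors outside $Z$ tend to constants. Take the leading coefficient in $\lambda$, and then the leading part along $S^\perp$. We find that the restriction of $D$ to a coset of the subtorus of $S$ kills a non-zero element of $\Gamma_Z$. This restriction is non-zero, since these cosets fill an invariant hypersurface, which cannot be $V_B$.

So $\Gamma_Z$ is the Mellin transform of a simple module with proper support. In rank one the support is a point and $Z\sim\emptyset$. In rank two the module has Euler characteristic one on the curve $V_Z$, so it is a regular connection of rank one on a thrice-punctured line. Hence $\Gamma_Z$ is the module of $\prod_{i=1}^3\Gamma(b_i+a_i)$, with $\sum b_i=0$ and $\sum a_i\in\Z$. Comparison on each line gives $2a_i\in\Z$, and the duplication formula gives the claim.

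iii. Rescaling the coordinate $c_b$ degenerates $\nabla_B$ to a hypersurface containing $\nabla_{B/b}\times\C$. Since $X_B$ projects into $X_{B/b}$, we can apply (d). Finally $R_B\simeq R_{B/b}$.\fin

\begin{corollary}\label{twice}
Let $B$ be admissible and non-defective, and suppose that $Z=B\cap S$ spans $S$ and that $B/S$ has corank two. Let $\b$ be the sum in $B$ of a part of $B/S$, with $\b\neq0$ and $\b+s(Z)\ne0$. If $Z^+=Z\cup\{\b,-\b-s(Z)\}$ is non-defective, it is admissible, and the conclusions of Lemma \ref{orders} {\rm ii.} hold with $Z^+$ in place of $\widehat Z$.
\end{corollary}
\pf Restrict first to the union of $Z$ and the part, using Proposition \ref{parts} iii., and then to $S$.\fin

\section{The blocks}

\begin{definition}\label{blocks}
A \textit{block} is a configuration of one of the following kinds.

i. A triple.

ii. A \textit{cycle}: the vectors $\a_i$, $-2\a_i$ and $e_i=\a_i+\a_{i+1}$ for $i\in\Z/n$, with $n$ odd, together with $-\sigma=-\sum\a_i$. In an \textit{affine} cycle, $n\ge3$ and the $\a_i$ are independent. In a \textit{projective} cycle, $n\ge5$, their only relation is $\sigma=0$, and $-\sigma$ is omitted.

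iii. A \textit{Dougall block}: the eleven vectors $-2x_i$, $x_i+x_j$ ($i<j$) and $-(x_1+\dots+x_4)$, where $x_1,\dots,x_4\in N\otimes\Q$ are independent.
\end{definition}

There is one type of cycle for each value $\rho\ge2$. The Gamma product of the last block is the one familiar from Dougall's sum and the de Branges--Wilson integral \cite{Wi}.

\begin{proposition}\label{examples}
Blocks are admissible, non-defective and indecomposable. Their Horn varieties are those listed in the Introduction. Their cuspidal forms are $1$, $\prod\a_i^2$ and $\sigma_3(x)^2$, where $\sigma_j$ denotes the $j$-th elementary symmetric function.
\end{proposition}
\pf The case of triples is clear. For an affine cycle, $T=(\C^*)^n/\pm1$, with coordinate subgroups $e_i$. The products $\xi_i\xi_{i+1}$ are coordinates on such a torus, so the Mellin transform of $\exp(-\sum\xi_i\xi_{i+1})$ is $\prod\Gamma(\a_i)$. That of its Fourier transform, the Gaussian of $\Delta_n$, is therefore $\prod\Gamma(e_i)\prod\Gamma(\frac12-\a_i)$. Away from the cone $\Delta_n=0$, which does not affect Mellin transforms, this Gaussian is the convolution of the delta module of $\{\Delta_n=1\}$ with an exponential on the subgroup $\sigma$. Dividing by $\Gamma(\sigma)$ and using the duplication formula, we obtain $\Gamma_B$.

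So affine cycles are admissible and non-defective. The square $H_B$ has degree $2n$ and is divisible by each $\a_i$, so it is $\prod\a_i^2$. Proposition \ref{minors} iii., applied to $-\sigma$, gives the projective cycles.

For the Dougall block, the coordinates of the Horn map are, up to constants,
\[y_i=\frac{\prod_{j\ne i}(x_i+x_j)}{x_i^2\sigma_1}=1+\frac{\sigma_3}{x_i^2\sigma_1}.\]
Put $\tan\theta_i=x_i^{-1}\sqrt{\sigma_3/\sigma_1}$. Then $y_i=\cos^{-2}\theta_i$ and $\sum\theta_i\in\pi\Z$. So the normalization of $V_B$ is the quotient by inversion of $\{t\in(\C^*)^4\mid\prod t_i=1,\ t_i\ne-1\}$. This manifold has topological Euler characteristic $-3$ and one fixed point, whence $\chi(V_B)=1$. The Cayley cubic $\sigma_3=0$ is contracted to a point, so the sextic $H_B$ is $\sigma_3^2$. All lines are thus regular. By Remark \ref{regular}, Proposition \ref{minors} and Corollary \ref{twice}, the admissible configuration without pairs attached to $V_B$ has at most one vector on each line. It is therefore $B$.

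Suppose that a block is decomposable, and use Lemma \ref{jacobian}. If $k\ge2$, the non-linear hypersurface $J=0$ is covered by the lines obtained by rescaling the $w_j$. No component of the forms above has this property. If $k=1$, each plane $\sp{\a_i,\a_{i+1}}$ lies in $S_0$ or in $S_1$, since it contains three unbalanced lines. The side can change only at an $\a_i$ spanning $S_0\cap S_1$, so it cannot change around a cycle. The same applies to the planes $\sp{x_i,x_{i+1}}$. One of the $S_j$ is then a line, a contradiction.\fin

\begin{remark}
The value of $\chi$ for the quadrics can be checked directly. The adjacency matrix of a union of paths has even rank, so every non-empty principal submatrix of $\Delta_n$ has odd rank. Inclusion--exclusion over the coordinate subspaces then gives $\chi=1$. The form $\Delta_3$ appears in the classification of toric polar Cremona maps of the plane \cite{BRS}, and related series attached to cycles appear in \cite{RR}.
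\end{remark}

\medskip
\centerline{\textbf{Part II: The classification}}
\medskip

We now show that there are no other indecomposable admissible configurations. \textit{In Sections \ref{simple}--\ref{cycles}, the configuration $B$ is admissible, non-defective and indecomposable, has rank $m\ge3$, and contains no pair.} We write $H_B=h^2$, and call a component $E$ of $h=0$ \textit{simple} if it has multiplicity one in $h$.

The proof rests on the fact that $\nabla_B$ has very few vanishing cycles. This forces the Horn map to contract a simple component, with lines, ruled surfaces or certain cubic surfaces as fibres. Lines lead to a decomposition, and cubics lead to a cycle or a Dougall block. What remains is a non-linear component fibred in quadrics. In Section \ref{end} we compare $B$ with $B/b$, which is known by induction, and show that the simple components cannot all be of this last kind.

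\section{Simple components}\label{simple}

Let $X^\circ$ be the open orbit of $X_B$. The map $(\xi,u)\mapsto c=(b(u)/\xi_b)_b$ parametrizes $\nabla_B$, and $\xi$ is the tangent covector at $c$. It identifies $X^\circ\times L$ with an open subset of the conormal variety. Modulo homotheties, the kernel of its differential is $\ker Q_u$, and its Jacobian ideal is generated by $H_B$. The components of $\SS(\IC_{\nabla_B})$ are conormal to orbits of $X_B$. Consequently:
\begin{equation}\label{only}
\text{only the conormal variety of $\nabla_B$ has covectors in $X^\circ$.}
\end{equation}

Let $E$ be a simple component and $Y$ the closure of the image of $X^\circ\times E$. For general $u\in E$, let $F\subset\P(X_B)$ be the closure of the component through $(1,\dots,1)$ of the fibre over $c=u$. Let $W$ be a slice of $\nabla_B$ transverse to $Y$ at this point. By (\ref{only}), the conormal variety of $Y$ is not in the singular support. So a general linear form has no vanishing cycles on $\IC_W$ at the origin.

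\begin{lemma}\label{fibres}
Either $F$ is a line and $Q_u$ has corank one, or $F$ is a surface in $\P^3$ and $Q_u$ has corank two. In the second case the dual $F^\vee$ is a surface, and is a component of the projectivized tangent cone of $W$.
\end{lemma}
\pf We have $\dim F\le\operatorname{corank}Q_u\le2$, and $W$ is a hypersurface in a space of dimension $\dim F+2$. If $F$ were a point, $W$ would be a curve with a singular branch, which has vanishing cycles. So $W$ is parametrized by $\epsilon^\mu(v(\xi)+O(\epsilon))$, where $\epsilon$ is an equation of $E$ and $\xi\in F$. The Jacobian ideal has order two in $\epsilon$.

If $\dim F=2$, this order is at least $3\mu-1$, with equality only if $[v]$ is generically an immersion. So $\mu=1$, and the image of $[v]$ is a surface whose dual is $F$.

If $\dim F=1$, a non-constant $[v]$ would give the odd order $2\mu-1$. So $[v]$ is constant, and $F$ is the pencil of planes containing it. Take one coordinate equal to $\epsilon^\mu$, and let $\mu'>\mu$ be the first order at which the others depend on $\xi$. Then $\mu+\mu'-1=2$, so $\mu=1$.\fin

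\begin{proposition}\label{noline}
The fibre $F$ is not a line.
\end{proposition}
\pf Suppose that it is. Let $\widetilde W$ be the normalization of the branch of $W$ given by $E$. Let $x$ be a general linear form in the pencil $F$ and $y$ a general linear form, and consider the finite map $(x,y)\colon\widetilde W\to\C^2$. It is ramified along the polar curve and along the cuspidal edges of $W$.

The conormal variety of a cuspidal edge lies in the singular support. If the edge were tangent to $v$, this variety would contain $F$, against (\ref{only}). A polar branch tangent to $v$ has limit covector $x$, and the conormal variety is smooth there. So exactly one branch of the ramification curve has image tangent to $x=0$. Near it $x=y^2(\xi^2+c(y))$, for a suitable coordinate $\xi$.

Let $M$ be the Milnor fibre of $y$ on $\widetilde W$. Its monodromy acts trivially on cohomology. In the coordinate $x/y$, the other branch points of $M\to\C$ stay near fixed non-zero values. Join our branch point to the boundary by a path avoiding these values. The two lifts of this path through the ramification point form an arc in $M$. Since $\xi^2$ is proportional to $1/y$ on it, the monodromy reverses this arc.

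The class of the arc in $H_1(M,\partial M)$ is therefore zero. So the arc cuts $M$ into two pieces, and these are exchanged by the monodromy. Their first homology must vanish, and $M$ is a disc. By \cite{BG} the curve $y=0$ is smooth, hence so is $\widetilde W$.

The order two of the Jacobian ideal along $E$ is the sum of two positive integers: the discrepancy of $E$ over $\widetilde W$, and the order along $E$ of the Jacobian ideal of $\widetilde W\to\C^3$. So $E$ is the blowing up of the origin. The Gauss map is not constant on it, so the latter ideal is the maximal ideal. Hence the Gauss map is regular on the blowing up $\mathcal V$ of the normalized branch along $Y$, and an exceptional curve $\mathcal C$ has $K_{\mathcal V}\cdot\mathcal C=-1$.

If $E$ is not one of the $b^\perp$, we pass to the quotient by $X^\circ$, and Lemma \ref{lines} gives a tight partition $B=\sum C_j$. Otherwise we first replace each $b$ by two vectors with sum $b$, one of them a new basis vector. This pulls back $\nabla_B$ by a linear surjection and adds $|C|$ to the rank of every subfamily $C$, so we reach the same conclusion.

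As $B$ is indecomposable, one class $C_0$ spans $N\otimes\C$. The line $F$ rescales the classes by distinct factors, so the vectors outside $C_0$ vanish on $E$. They have sum zero and $B$ has no pair, so there are at least three of them. By Lemma \ref{orders}, $H_B$ has order at least three along $E$, a contradiction.\fin

\begin{notation}
Let $\Lambda\subset\C^B$ be the four-dimensional span of $F$. For $z\in\Lambda$, the coordinatewise product $uz$ belongs to $L$. Let $B_\ell$ be the set of those $b$ whose coordinate restricts to a given form $\ell$ on $\Lambda$, and put $\b_\ell=s(B_\ell)$. The plane $\ell=0$ is \textit{active} if $\b_\ell\ne0$. We have $B\sim\bar B+B^\flat$, where $\bar B$ consists of the non-zero $\b_\ell$ and $B^\flat=\sum\widehat B_\ell$. The map $\psi_{B^\flat}$ is constant on $u\Lambda$.
\end{notation}

The function $\prod\ell^{\b_\ell}$ is constant on $F$ but not on $\Lambda$. So there are active planes, and
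\begin{equation}\label{div}
\sum_\ell\ord_\Gamma(\ell)\,\b_\ell=0\quad\text{for every curve }\Gamma\subset F .
\end{equation}
If $F$ is ruled, each active plane meets a general ruling at a point of another active plane. It therefore contains a \textit{directrix}, that is, a line meeting all the rulings. Since $F$ is neither a plane nor a cone, the directrices are skew, and three of them determine $F$ as a quadric.

\begin{lemma}\label{cubics}
If $F$ is not ruled, then in suitable coordinates one of the following holds.

{\rm i.} $F$ is the Cayley cubic $\sigma_3(z)=0$. The active planes are among $z_i$, $z_i+z_j$ and $\sigma_1(z)$, with $\b_\ell$ equal to $-2x_i$, $x_i+x_j$ and $-\sum x_i$, for some $x_i\in N\otimes\Q$.

{\rm ii.} $F$ is the cubic $wy_1y_2=z^2(y_1+y_2)$. The active planes are $w$, $z$, $y_1$, $y_2$ and $y_1+y_2$, with $\b_\ell$ equal to $\a$, $-2\a$, $\a$, $\a$ and $-\a$, for some $\a\in N$.
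\end{lemma}
\pf By (d), a general linear form has no vanishing cycles on the intersection complex of the cone over $F^\vee$. Its Milnor fibre is the complement of a plane section. So the vanishing homology of the normalized plane section is zero; this is the condition studied by Zak \cite{Za} for smooth surfaces. A vanishing cycle then separates the section, and the general tangent plane cuts $F^\vee$ in a reducible curve.

The Kronecker--Castelnuovo theorem \cite{Ca} says that a surface in $\P^3$ with a two-dimensional family of reducible plane sections is ruled or is a Steiner quartic, that is, a projection of the Veronese surface. The dual of a ruled surface is ruled. The duals of Steiner quartics are the cubic symmetroids with singularities $4A_1$, $2A_1+A_3$ and $A_1+A_5$ (see \cite[Chapters 2 and 9]{Do}). These are the two cubics of the statement and $wxz+y^2z+x^3=0$.

By (\ref{div}), an active plane cuts $F$ only in lines. The three cubics have $9$, $5$ and $2$ lines, and $11$, $5$ and $2$ such planes. For the first, (\ref{div}) reads $\b_i+\b_j+2\b_{ij}=0$ and $\b_{ij}+\b_{kl}+\b_{\sigma_1}=0$, which gives i. For the second it gives ii. For the third it has only the zero solution.\fin

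\begin{proposition}\label{nonlinear}
If $E$ is not a rational hyperplane, then $F$ is a smooth quadric or $B$ is a Dougall block.
\end{proposition}
\pf On $u\Lambda$ we have $\b_\ell=\b_\ell(u)\ell$, and now $\b_\ell(u)\ne0$ for every active plane. Suppose that $F$ is ruled with at most two directrices. Then $\Phi_{\bar B}|_{u\Lambda}$ is a sum of at most two non-linear functions of separate pairs of variables, and its gradient cannot be constant on $F$. Case ii.\ of Lemma \ref{cubics} is also excluded, since the $\b_\ell$ are pairwise non-parallel.

In case i., the relations (\ref{div}) show that $x_i(uz)=\lambda z_i$ with a common $\lambda\ne0$. So $\bar B$ is a Dougall block, and $E$ is the cone $\sigma_3(x)=0$, which does not contain $u\Lambda$. The spaces $u\Lambda$ therefore sweep out $L$, and $\rho(B^\flat)\le m-4$. The sum $\bar B+B^\flat$ is tight, so $B\approx\bar B$. We conclude by Proposition \ref{dictionary}.\fin

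\begin{remark}\label{rulings}
A ruling through $(1,\dots,1)$ has the form $1+ty$, where $y\in\ker Q_u$ and the level sets of $y$ have sum zero in $B$. These properties pass to limits of $y$ modulo constants. At any point of $E$ where $dh\ne0$, the form $Q_u$ has corank two, and its normal derivative is a non-degenerate form $Q'$ on the kernel. If $F$ is a quadric, the two isotropic lines of $Q'$ vary holomorphically near this point, and at general points they give the two rulings.
\end{remark}

\begin{proposition}\label{notriple}
Suppose that $E$ is not a rational hyperplane and that $F$ is a quadric. Then there is no triple $\Theta\subset B$ with $dh\ne0$ at a point of $E\cap\Theta^\perp$.
\end{proposition}
\pf The two rulings give two partitions of $B$ into configurations, which we call rows and columns. Suppose that $\Theta$ exists. At the given point, its indicator function lies in $\ker Q_u$ and is isotropic. By Remark \ref{rulings}, we may assume that $\Theta$ is a row. It is not contained in a column, since $Q'$ is non-degenerate.

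Write $F$ as $z=pq$. The active planes are tangent planes $\ell_{ij}=z-q_jp-p_iq+p_iq_j$, where $i$ is a row and $j$ a column. Write $\b_{ij}=u_{ij}\ell_{ij}$ on $u\Lambda$. Since each row has sum zero, $\sum_ju_{ij}=\sum_ju_{ij}q_j=0$. So the row $\Theta$ has exactly three non-zero entries. Along $F$, the Hessian of $\Phi_{\bar B}|_{u\Lambda}$ is
\[\varphi\,d(z-pq)^2,\qquad\varphi=\sum_{i,j}\frac{u_{ij}}{(p-p_i)(q-q_j)} .\]
The residue of $\varphi$ along the row $\Theta$ has three poles and no zero, as a section of $\mathcal O(-3)$. Hence $\varphi$ vanishes identically on no line $q=\mathrm{const}$.

We now view $Y$ in $V_B$, and let $\mathcal V$ be the normalized blowing up of $V_B$ along $Y$, near a general point. The component $E$ of its exceptional divisor is reduced, with fibre the smooth quadric $F^\vee\simeq F$. Away from the other components, this Cartier divisor is smooth. So there $\mathcal V$ is smooth and immersed in the blowing up of $T$, transversally to the exceptional divisor, and the Gauss map is regular.

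Suppose that another component meets $F^\vee$ along an irreducible curve $\Gamma$. Transversally to the cone over $\Gamma$, the normalized deformation of $W$ to its tangent cone is a family of curves with reducible special fibre. Its nearby cycles have as a punctual subquotient the permutation module on the branches other than $F^\vee$. So the intersection complex of the cone over $\Gamma$ is one of their constituents. Its space of vanishing cycles for a general linear form has dimension $\deg\Gamma-1$. By (d), $\Gamma$ is a line.

It is not a line $q=\mathrm{const}$. Indeed, the spaces $\P(u\Lambda)$ form the projectivized conormal bundle of $Y$. Blow up this line in each of them if it comes from an active column, in which case $\varphi$ has a simple pole along it. Since columns have sum zero, $\psi_B$ is regular near the general point of the line in the strict transform of $F$. By the formula for the Hessian, its normal derivative does not vanish there. So it lifts to a local isomorphism onto an open subset of $\mathcal V$ which meets no other component.

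A general line $\mathcal C=\{p=\mathrm{const}\}$ therefore avoids the other components, and $K_{\mathcal V}\cdot\mathcal C=-2+1=-1$. Lemma \ref{lines} gives a tight partition of $B$. No class spans $N\otimes\C$, so $B$ is decomposable, a contradiction.\fin

\section{Simple hyperplanes}

Let $\nu\in N$ be non-zero. We denote by $C_j\subset B$ the parts of $B/\nu$, and by $\ell_j$ the corresponding forms on a general fibre $\Lambda'$ of its Horn map. We write $s(C_j)=n_j\nu$ and put $K=\sum n_j\,d\ell_j^2/\ell_j^2$.

\begin{lemma}\label{jump}
Suppose that $n_0=0$, that $K$ is invertible at the general point of $\ell_0=0$, and that $K^{-1}(d\ell_0,d\ell_0)$ vanishes there to order at most one. Then $\rho(C_0)=\rho(C_0/\nu)$.
\end{lemma}
\pf Use Notation \ref{U} for the parts of $B/\nu$, and put $t=\nu(u)$. For small fixed $t$, the Hessian of $\Phi_{\widehat C_j}$ has a single small eigenvalue $\epsilon_j$, in a direction close to the radial one. The image of its inverse in $U\otimes U$ is $\eta_j^2/\epsilon_j$ plus a holomorphic term, where $\eta_j=w_j/\ell_j$ at $t=0$. With this normalization, $\epsilon_j=-n_jt/\ell_j^2+O(t^2)$.

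Up to a unit and a monomial in $t$ and the $\ell_j$, the function $g_B$ is $\prod\epsilon_j$ times the determinant of the sum of these images. This product is affine in each $\epsilon_j$. By the Cauchy--Binet formula, its part of lowest degree in the $\epsilon_j$ is the determinant of $\sum\epsilon_j\,d\ell_j^2$ on $\Lambda'$.

Restrict to a surface with small coordinates $\ell=\ell_0$ and $r=t/\ell$, through a general point of $\ell_0=0$. If $\rho(C_0)>\rho(C_0/\nu)$, then $\epsilon_0\ne0$. By homogeneity, $\epsilon_0$ is then $r^{p+1}/\ell$ times a unit, with $p\ge1$. The coefficient of $\epsilon_0$ does not involve $\eta_0$. So up to a monomial and a unit, $H_B$ equals
\[\ell^2+r^p\bigl(K^{-1}(d\ell,d\ell)+O(r\ell)\bigr)\cdot\text{unit}.\]
This is either $\ell^2+r^p\cdot\text{unit}$ or $\ell(\ell+r^p\cdot\text{unit})$. In both cases it has a reduced branch other than the axes, whereas $H_B$ is a square.\fin

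\begin{definition}
A vector $\a$ is a \textit{vertex} of $B$ if $\a^\perp$ is a simple component, the vectors of $B$ on its line are $\a$ and $-2\a$, and $B/\a$ has corank two, with three parts of sums $\a,\a,-\a$. Every other part $C$ is required to satisfy $s(C)=0$ and $\rho(C)=\rho(C/\a)$.
\end{definition}

\begin{proposition}\label{hyperplane}
If the simple component $E$ is a rational hyperplane, then $E=\a^\perp$ for a vertex $\a$, and $F$ is not ruled.
\end{proposition}
\pf Let $E=\nu^\perp$. The equations of $X^\circ$, read modulo $\nu$, show that $F$ lies in $\Lambda'\oplus\C^{B_\nu}$. The remaining equation is $R=1$, where $R=\prod\ell^{\,n_\ell}$ and $\b_\ell=n_\ell\nu$. So $\Lambda=\Lambda'\oplus\C^{B_\nu}$. The active planes span $\Lambda^*$, since $F$ is not a cone. The nearby level sets of $R$ give surfaces of the same type as $F$, with the same active planes.

We claim that $\Lambda^*=P_1\oplus P_2$, where $\dim P_i=2$ and every active form lies in $P_1$ or in $P_2$. If $F$ is ruled, the active planes cannot involve three directrices, since these would determine $F$. So they involve two, and the sum of the $n_\ell$ in each $P_i$ is zero. In case ii.\ of Lemma \ref{cubics}, take $P_1=\sp{w,z}$ and $P_2=\sp{y_1,y_2}$.

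In case i., the matroid of the active planes is disconnected, since otherwise they would determine finitely many Cayley cubics. A splitting with ranks one and three would give an equation $z^kA=A'$, where $A$ and $A'$ are products of linear forms in three other variables. For $k=1$ this cubic has a double point which is not a node, and for $k\geq2$ all its singular points lie in $z=0$. Neither holds for the Cayley cubic, and the claim follows.

Put $P_i'=P_i\cap\Lambda'^*$, so that $\Lambda'^*=P_1'\oplus P_2'$. Suppose that both are non-zero. Then $K=K_1\oplus K_2$. Each $K_i$ is generically invertible: in rank two, the leading coefficient of $\det K_i$ at $\ell_j=0$ is a non-zero multiple of $n_j\sum_{l\ne j}n_l$, and these numbers cannot all vanish. If $\ell_0\notin P_1'\cup P_2'$, then $K^{-1}(d\ell_0,d\ell_0)$ is the sum of two non-zero homogeneous functions of degree two in separate variables. Rescaling one group of variables shows that its order on $\ell_0=0$ is at most one. So Lemma \ref{jump} applies to all such parts.

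Let $D_i$ be the union of the parts with $\ell_j\in P_i'$. Proposition \ref{parts} gives $\rho(\widehat D_i)\le\rho(D_i/\nu)+\dim P_i'$, and $\sum_j\rho(C_j/\nu)=m-1-\dim\Lambda'$. Hence $B$ is $\approx$ the tight sum of $\widehat D_1$, $\widehat D_2$ and the remaining parts, and $\rho(\widehat D_i)\ge1$. This is a contradiction.

So one of the $P_i$ is spanned by the coordinates of two vectors of $B_\nu$, and contains no other active form. These vectors do not form a pair, so $F$ is not ruled. Case i.\ would give a splitting with ranks one and three. We are thus in case ii., with $B_\nu=\{\a,-2\a\}$ and
\[K=\frac{dy_1^2}{y_1^2}+\frac{dy_2^2}{y_2^2}-\frac{d(y_1+y_2)^2}{(y_1+y_2)^2},\qquad\det K=\frac{2}{y_1y_2(y_1+y_2)^2}.\]
Since $K$ takes the value $1$ on the Euler vector, $K^{-1}(d\ell_0,d\ell_0)$ does not vanish on $\ell_0=0$. Lemma \ref{jump} applies to all the other parts.\fin

\section{Cycles of vertices}\label{cycles}

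\begin{proposition}\label{cycle}
If $B$ has a vertex, then $B$ is a cycle.
\end{proposition}
\pf Let $\a$ be a vertex, and let $C_1,C_2,C_3$ be the parts with sums $\a,\a,-\a$. Refine the other parts into non-defective configurations. Those with $\rho=0$ are balanced lines; denote the others by $C_j$, $j\in I$. Then
\[B\approx\widehat C_1+\widehat C_2+\widehat C_3+\sum_{j\in I}C_j,\]
all the terms are non-defective, and their dimensions $\rho$ add up to $m$.

We work on the hyperplane $\a=1$. For $i\le3$, let $\A_i\subset\sp{\widehat C_i}^*$ be the affine space $\a=1$. As in Notation \ref{U}, our hyperplane is defined in $\prod\A_i\times\prod\sp{C_j}^*$ by an equation $\sum w=0$ in a space $U$. Here $\dim U=|I|+1$, and the maps $w_1,w_2,w_3$ are affine. If $\dim W_{I'}=|I'|$ for a non-empty $I'\subset I$, the remaining terms have rank $m-\sum_{I'}\rho(C_j)$, and $B$ is decomposable. So
\begin{equation}\label{strict}
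\dim W_{I'}>|I'|\quad\text{for }\emptyset\neq I'\subset I .
\end{equation}
For general $x_j\in\sp{C_j}^*$, put $\tau=\bigwedge_{j\in I}w_j(x_j)\in U^*$. By (\ref{strict}) and Lemma \ref{constant}, these forms $\tau$ span $U^*$. The component $\tau_j\in\sp{C_j}$ of $\tau$ is tangent to $V_{C_j}$. So the equations $\partial\log\psi_{C_j}=\tau_j$ define a vector field $\partial$ on the space of the points $[x_j]$, for which we fix local representatives.

Fix the $x_j$, and put $\mu_i=\tau(w_i)$. A point of $\prod\A_i$ with $\mu_1+\mu_2+\mu_3=0$ determines a point $u$, whose components for $j\in I$ are $\ell_jx_j$. The $\ell_j$ are affine functions. The formula for a bordered determinant gives, up to a constant,
\begin{equation}\label{Omega}
H_B=\Omega\cdot\prod_{i\le3}H_{\widehat C_i}\cdot\prod_{j\in I}H_{C_j}(x_j)\cdot\prod\ell^{\,k_\ell}.
\end{equation}
The last product runs over the $\ell_j$ and the forms of the balanced lines. The function $\Omega$ is the sum of the values on $\tau$ of the inverse Hessians of all the terms. Differentiating $\tau(w_j)=0$ shows that the term $j\in I$ contributes $-(\partial\tau)(w_j)$. Since $\sum w=0$, we get
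\[\Omega=\omega_1+\omega_2+\omega_3,\qquad\omega_i=\bigl(G_{\widehat C_i}|_{\A_i}\bigr)^{-1}(\tau,\tau)+(\partial\tau)(w_i).\]
The function $\omega_i$ is defined on $\A_i$. Its leading term at infinity is $-\mu_i^2$ for $i=1,2$, and $\mu_3^2$ for $i=3$. So that of $\Omega$ is $2\mu_1\mu_2$.

\begin{claim}\label{product}
We have $\Omega=2(\mu_1+a_1)(\mu_2+a_2)$, where $a_1,a_2$ depend only on the $x_j$.
\end{claim}
\noindent\textit{Proof of the claim.} The leading form of the numerator of $\Omega$ is a product of functions of the separate $\A_i$. The linear part of a factor $\ell$ of (\ref{Omega}) is not a function of a single $\A_i$, since distinct parts have distinct forms on $\Lambda'$. So $\ell$ does not divide this numerator. As $H_B$ is a square, $\Omega$ has no simple zero along a divisor which dominates each $\A_i$.

If $\omega_i$ were not a function of $\mu_i$, there would be such a zero, because the sum of the other two terms is not constant when $\mu_i$ is fixed. So $\omega_i$ is a rational function of $\mu_i$. If it had a pole, we could fix $\mu_i$ near that pole, and $\Omega$ would have a large simple root in the remaining variable. So the $\omega_i$ are quadratic polynomials, and $\Omega=2(\mu_1+a_1)(\mu_2+a_2)+a$. A hyperbola is again a forbidden divisor, so $a=0$.\fin

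The factors $\ell$ are pairwise non-proportional, so the exponents $k_\ell$ are even. We may thus remove the balanced lines when we apply Lemma \ref{separation}.

The hyperplane $\mu_1+a_1=0$ must be a component of $H_{\widehat C_1}=0$, so it does not depend on $\tau$. As the forms $\tau$ span $U^*$, the linear part of $w_1$ has rank one. By Lemma \ref{separation}, $\widehat C_1$ has rank two. By Propositions \ref{parts} iii.\ and \ref{minors} ii., $C_1\cup\{\a,-2\a\}$ is a Veronese configuration. The same holds for $C_2$, so
\[C_i=\{\g_i,-2\g_i,\a+\g_i\},\qquad H_{\widehat C_i}=\g_i\qquad(i=1,2).\]
We call $\g_1$ and $\g_2$ the \textit{neighbours} of $\a$. By (\ref{Omega}) the component $\g_i^\perp$ is simple, so $\g_i$ is a vertex by Proposition \ref{hyperplane}. The set $\{\a,-2\a,\a+\g_i\}$ is a whole part of $B/\g_i$. Otherwise, passing to the quotient by $\a$ would lower the dimension of the part containing it, and $B/\sp{\a,\g_i}$ would be defective. So $\a$ is a neighbour of $\g_i$.

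We obtain a closed chain of distinct vertices $\a_1=\a,\ \a_2=\g_1,\ \dots,\ \a_n=\g_2$, with $n\ge3$. Each $e_i=\a_i+\a_{i+1}$ is the only vector of $B$ on its line.

\begin{claim}\label{vector}
There is $v\in L$ with $\a_2(v)=1$ and $\a_3(v)=-1$ which vanishes on every unbalanced line except those of $\a_2,\a_3,e_1,e_3$.
\end{claim}
\noindent\textit{Proof of the claim.} Moving constants into $w_3$, write $w_i=\g_i\d_i$ and $c_i=\tau(\d_i)$ for $i=1,2$. The inverse Hessian on $\A_i$ is $-\g_i(1+\g_i)$, so $\omega_i=-\mu_i^2+(\partial c_i/c_i-c_i)\mu_i$. Since $\Omega=2\mu_1\mu_2$ and $\omega_3$ is a function of $\mu_1+\mu_2$, we have
\begin{equation}\label{riccati}
\partial c_1/c_1-c_1=\partial c_2/c_2-c_2 .
\end{equation}
Define $t_i$ on the integral curves of $\partial$ by $\partial\log t_i=-c_i$. Then (\ref{riccati}) says that $t_1$ is an affine function of $t_2$ on each curve.

Suppose first that $\d_1$ and $\d_2$ are proportional. Then they are equal, by (\ref{riccati}). This gives a vector $v$ supported on $C_1\cup C_2$, with $\a_2(v)=1$ and $\a_n(v)=-1$. Both $e_2(v)$ and $\a_3(v)$ lie in $\{0,-1\}$, and $e_2(v)=1+\a_3(v)$. So $n=3$, and $v$ is as required.

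Suppose now that $c_1/c_2$ is not constant. The $c_i$ are multilinear in the $x_j$, and $c_1c_2\prod H_{C_j}(x_j)$ is a square by (\ref{Omega}). Hence $c_1/c_2=\prod_{j\in I_1}f_j/g_j$, where $I_1\ne\emptyset$ and $f_j,g_j$ are independent linear forms in $x_j$.

Let $p\in I_1$. The vectors $\d_1,\d_2$ form a basis of $U/\sp{w_j:j\ne p}$, in which the coordinates of $w_p$ are multiples of $g_p$ and $f_p$. By (\ref{strict}) and Lemma \ref{constant}, $W_p$ is a plane. It has a basis $\d',\d''$, given by $f_p=0$ and $g_p=0$, whose images in this quotient are proportional to $\d_1,\d_2$. Let $I'\subset I\setminus\{p\}$ be the support of the expansion of $\d_1$ modulo $\d'$, and define $I''$ in the same way from $\d_2$ and $\d''$.

If $I'$ is not empty, Lemma \ref{constant} and (\ref{strict}) show that $W_{I'}$ has dimension $|I'|+1$ and contains $\d_1$ and $\d'$. The same holds for $I''$. The two sets are disjoint, since otherwise $I'\cup I''\cup\{p\}$ would violate (\ref{strict}). So the three factors of
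\[\frac{c_1}{c_2}=\frac{\tau(\d_1)}{\tau(\d')}\cdot\frac{\tau(\d')}{\tau(\d'')}\cdot\frac{\tau(\d'')}{\tau(\d_2)}\]
depend on the disjoint sets of indices $I'$, $\{p\}$ and $I''$. If $I'\neq\emptyset$, the first factor is not constant. It then involves an index of $I_1$ whose own set $I'$ is smaller. We may therefore choose $p$ with $I'=\emptyset$, so that $-\d_1=w_p(v')$ for some $v'$. By Lemma \ref{separation}, $C_p$ has rank two.

Define $t''$ by $\partial\log t''=\tau(\d'')$. On an integral curve, $t_2$ is a function of $t''$ determined by the $x_j$ with $j\in I''$. The equation of $V_{C_p}$ gives $t_1=\phi(ct'')$, where the constant $c$ can be varied independently. All these functions lie in the span of $1$ and $t_2$, so $\phi(t)=\phi_0+\phi_1t^k$. Here $\phi_0\ne0$, since $V_{C_p}$ is not a coset. The logarithmic Gauss map $k(t_1-\phi_0)/t_1$ is birational, so $t_1$ is a coordinate on $\P(\sp{C_p}^*)$.

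It follows that $C_p$ has three unbalanced lines, situated at $t_1=0,\infty,\phi_0$. Their sums $b_0,b_\infty,b_1$ take the values $1,-1,0$ on $v'$, and up to constants $f_p=b_1$ and $g_p=b_0$. Since $f_pg_pH_{C_p}$ is a square, the line of $b_0$ carries an even number of vectors, and that of $b_\infty$ an odd number. So the first is not the line of an $e_i$, and the second is not that of a vertex.

The relation $\d_1+w_p(v')=0$ defines $v\in L$ with $\a_2(v)=1$. It vanishes on the unbalanced lines other than those of $\a_2,e_1,b_0,b_\infty$. Again $e_2(v)$ and $\a_3(v)$ lie in $\{0,-1\}$, so $\a_3(v)=-1$ and $b_0=-\a_3$. Then $e_3(v)=-1$, so $b_\infty=e_3$.\fin

Claim \ref{vector} holds for any two consecutive vertices of the chain. So the $\a_i$ satisfy no relation other than possibly $\sigma=\sum\a_i=0$, and their span meets the span of the unbalanced lines outside the chain within $\C\sigma$. Since $B$ is indecomposable, $B\approx\{-\a_i,e_i\}_{i}\cup\{-\sigma\}$.

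Suppose that $n$ is even. Then $B/\a_1$ is $\approx$ the sum of the circuit
\[\{e_2,e_4,\dots,e_{n-2},e_{n-1},-\a_{n-1},-\sigma\}\]
and of the triples $\{-\a_i,-\a_{i+1},e_i\}$ for $i=n-3,n-5,\dots,3$. Each triple meets the span of the preceding terms in a line. So $B/\a_1$ is non-defective, which is false. Hence $n$ is odd. If $n=3$ then $\sigma\ne0$, because $m\ge3$. So $B$ is a cycle, by Propositions \ref{dictionary} and \ref{examples}.\fin

\section{The main result}\label{end}

\begin{theorem}\label{main}
For an irreducible closed subvariety $V$ of a complex torus, the following are equivalent.
\begin{enumerate}
\item[{\rm i.}] $\chi(V)=1$.
\item[{\rm ii.}] $V$ is a translate of $V_B$, where $B$ is a tight sum of blocks.
\item[{\rm iii.}] $V$ has finite stabilizer and is a translate of the closure of $V_{B_1}\cdots V_{B_r}$, where the $B_j$ are blocks and $\dim V=\sum\dim V_{B_j}$.
\end{enumerate}
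A configuration is admissible if and only if it is a tight sum of blocks up to pairs. No block can be removed from the list.
\end{theorem}
\pf Clearly ii.\ implies iii. In iii., a general $u\in L$ is conormal to $V$ at a general point of the product, which is then $\prod\psi_{B_j}(u)$; this gives ii. By Proposition \ref{examples} and Lemma \ref{factors}, ii.\ implies i. The last two assertions follow from the equivalence, by Propositions \ref{dictionary} and \ref{examples}.

We prove that i.\ implies ii.\ by induction on $\dim V$. Let $B$ be the admissible configuration without pairs attached to $V$. By Proposition \ref{parts} and Lemma \ref{factors}, we may assume that $B$ is non-defective and indecomposable, and that $m\ge3$. Suppose that $B$ is not a block. Propositions \ref{noline}, \ref{nonlinear}, \ref{hyperplane} and \ref{cycle} give:

\smallskip
$(*)$ \textit{No simple component is a rational hyperplane. On every simple component $Q_u$ has corank two and $F$ is a quadric.}
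\smallskip

By Lemma \ref{orders} there is an unbalanced line with non-defective quotient. It carries a single vector $b$, by Proposition \ref{minors} i. The configuration $B'=B/b$ is admissible, so by induction it is a tight sum of blocks up to pairs.

\begin{claim}\label{single}
A regular line $\nu$ of $B'$ carries at most one vector.
\end{claim}
\noindent\textit{Proof of the claim.} Let $\Pi$ be the plane over $\nu$, put $Z=B\cap\Pi$, and suppose that $|Z|\ge3$. If $Z$ is a triple, then $h|_{b^\perp}$ has a simple zero along $Z^\perp$, against Proposition \ref{notriple}. If $Z$ is a Veronese configuration, then $H_B$ has order at most four along $\Pi^\perp$. Its two double lines then give simple hyperplanes, against $(*)$.

By Proposition \ref{minors} ii.\ and Remark \ref{regular}, two cases remain. In the first, $B/\Pi$ is non-defective and $s(Z)\ne0$, and we put $Z^+=\widehat Z$. If $Z^+$ were defective, $Z\setminus\{b\}$ would be a union of balanced lines. Each of them would have a non-defective quotient by Lemma \ref{orders} ii., so it would consist of pairs. Hence $Z^+$ is non-defective.

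In the second case, $\nu$ is balanced, and $B/\Pi$ has corank two and a part whose sum $\b$ is non-zero modulo $b$. We take $Z^+$ as in Corollary \ref{twice}. It is non-defective, since the line of $b$ is unbalanced.

In both cases $Z^+$ is a triple together with one or two pairs, each containing an added vector. In the second case $s(Z)$ is a multiple of $b$, which is non-zero since $Z$ is not a triple. So the two added vectors are not parallel. The line of a pair is therefore a factor of multiplicity two of $H_{Z^+}$. If it contains no vector of the triple, $Q$ has corank one along it, and $B$ has a simple component of corank one. Otherwise it carries two vectors of $B$, and gives a simple hyperplane. Both contradict $(*)$.\fin

\textit{Suppose that $B'$ involves at least two blocks.} Apply Lemma \ref{jacobian} to $B'$. A line outside the $S_j$ is balanced and regular, so it is empty by Claim \ref{single}. If $k=1$, Lemma \ref{separation} applies to the plane over $S_0\cap S_1$, and $B$ is decomposable.

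So $k\geq2$, and $B'=\sum D_j'$, where $D'_j=B'\cap S_j$ is non-defective. Let $E'=\{J=0\}$. Since $J$ is not linear and is smooth along $S_j^\perp$, it does not come from $S_j^*$. So $E'$ dominates each $S_j^*$, and lies in a simple component $E$ of $B$, with $dh\ne0$ at a general $u\in E'$.

At $u$ there is a second relation $\sum y_jw_j=0$. The $y_j$ are distinct, as one sees by specializing to $S_j^\perp$. The function $y$ equal to $y_j$ on $D_j'$ is an isotropic vector of $\ker Q_u$. By Remark \ref{rulings}, it is the limit of vectors $y(t)$ defining rulings, along an arc $u(t)$ in $E$ with $b(u(t))=t$. Its level sets in $B$ are configurations $D_j$ which lift the $D'_j$. Say that $b\in D_0$. Then $\rho(D_0)\le\rho(D_0')+1$.

Let $j\ne0$. We show that $\rho(D_j)\le\rho(D_j')$, which is clear if $b\notin\sp{D_j}$. Otherwise normalize $y$ by $y_j=0$, and let $X\in\sp{D_j}^*$ be the derivative of $u(t)y(t)$ at $t=0$. Then $b(X)=y_0\neq0$. On $D_j$ we have $X=u\,\dot y(0)$, where $\dot y(0)$ is constant on subconfigurations which partition $D_j$. So $\psi_{D_j}$ is constant on the line $u+\C X$. These lines cross $b^\perp\subset\sp{D_j}^*$ transversally at general points, so they sweep out $\sp{D_j}^*$. Hence $D_j$ is defective, as required. The sum $B=\sum D_j$ is therefore tight, a contradiction.

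\textit{Suppose that $B'$ involves a single block.} If it is a triple, Claim \ref{single} shows that $B$ consists of four vectors of rank three, and is decomposable. If it is a Dougall block, its Cayley cubic lies in a simple component of $B$. By $(*)$ and Remark \ref{rulings}, the cubic would contain a line through its general point, which is false.

So $B'$ is a cycle of length $n$ together with pairs, which lie on the lines of the $\a_i$ by Claim \ref{single}. By Proposition \ref{hyperplane} applied to the cycle, the $\a_i$ are its vertices, and their fibres are not ruled. The argument just given shows that each of these lines carries a pair.

Let $Z_i$ be the set of vectors of $B$ in the plane over $\a_i$, so that $|Z_i|\geq5$. Apply Corollary \ref{twice} with the part of sum $-\a_i$. Neither added vector is parallel to $b$. So $|Z_i|=5$, and $Z_i$ contains a triple through $b$. Thus the triples of $B$ containing $b$ span at least $n$ distinct planes. This holds for every possible choice of $b$, with the same $n$, since $m$ determines the type of the cycle.

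The vector $e\in B$ over $e_1$ is such a choice, by Lemma \ref{orders}. A triple through $e$ projects to a plane through $e_1$ containing three lines of the cycle. One such plane is $\sp{\a_1,\a_2}$. The only others are $\sp{\a_3,\sigma}$ when $n=3$, and $\sp{e_3,\a_5}$ and $\sp{e_4,\a_3}$ for the projective cycle with $n=5$. Each of them lifts to at most one plane spanned by a triple through $e$, because each of $-\a_1$, $-\sigma$, $e_3$, $e_4$ occurs at most once in $B'$. This gives fewer than $n$ planes, which is the final contradiction.\fin

\begin{remark}
Lemma \ref{hall} makes condition ii.\ a finite list of rank inequalities. If $V$ is smooth, no Dougall block occurs. Indeed the proof of Lemma \ref{factors} shows that the singular point of the normalized threefold would produce a singular branch of $V$. So the smooth varieties of maximum likelihood degree one are built from lines and quadrics alone.
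\end{remark}

\section{Interpretation in terms of rational hypergeometric functions}\label{gkz}

Let $A$ be a finite set of lattice points in an affine hyperplane not through the origin. Following \cite{CDS}, one calls $A$ \textit{gkz-rational} if its discriminant $D_A$ is not a monomial and divides the denominator of a rational $A$-hypergeometric function. Every non-monomial irreducible factor of the denominator of such a function is the discriminant of a gkz-rational face of $A$ \cite[Section 3]{CDS}. A pyramid is not gkz-rational. Otherwise the Gale dual $B$ of $A$ is a configuration in our sense, and $X_B$ is the toric cone of $A$.

\begin{corollary}
The set $A$ is gkz-rational if and only if $B\sim B_1+\dots+B_r$, where the $B_j$ are blocks,
\[\sum_{j=1}^r(\rk B_j-1)=\rk B-1,\quad\text{and}\quad\dim\sum_{j\in I}\sp{B_j}>\sum_{j\in I}(\rk B_j-1)\ \text{ for all }I\ne\emptyset .\]
\end{corollary}
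\pf By Theorem \ref{main} and Lemma \ref{hall}, the condition says that $B$ is non-defective and admissible.

Let $f$ be a rational hypergeometric function with a pole along $\nabla_B$. The module $\mathcal Df$ has $\IC_{\nabla_B}$ as a constituent, and its Fourier transform is supported on $X_B$. So $B$ is admissible.

Conversely, $\IC_{\nabla_B}$ is a submodule of $\mathcal O[1/D_A]/\mathcal O$. If $B$ is admissible, it contains a non-zero homogeneous element killed by the toric operators. Lift it to a homogeneous rational function $f$. A finite set of generators of the toric ideal sends $f$ to polynomials. So a sufficiently high derivative of $f$ is hypergeometric, and it still has a pole along $\nabla_B$.\fin

\begin{remark}
Conjecture 1.3 of \cite{CDS} asserts that a gkz-rational set is an essential Cayley configuration. If such a set has dimension $2r$, its Gale dual is a union of $r+1$ configurations, so it has at least $3r+3$ vectors when there is no pair. A cycle has $r=n$ and at most $3n+1$ vectors, and the Dougall block has $r=3$ and eleven vectors. So the conjecture fails for every block other than the triple.
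\end{remark}

\end{document}
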